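\documentclass[oneside,11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\db}{\bar\partial}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\SL}{\mathrm{SL}}

\begin{document}

\title[On Hermitian--Einstein metrics]{On Hermitian--Einstein metrics over manifolds of bounded geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C07, Secondary 58E20, 32L05}

\begin{abstract}
We extend the Kobayashi--Hitchin correspondence to all complete noncompact K\"ahler manifolds of bounded geometry. A Higgs bundle of bounded geometry is stable if and only if it has a Hermitian--Einstein metric quasi-isometric to the given metric and none of its pointed limits splits. No decay, integrability or symmetry is assumed. Over the hyperbolic plane we obtain a non-abelian Hodge correspondence between stable Higgs bundles and the stable maps of Riestenberg and Smillie.
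\end{abstract}
\maketitle

\section{Introduction}

\subsection{The main definitions and notation}

Throughout, $(X,\omega)$ is a connected, complete, noncompact K\"ahler manifold of \emph{bounded geometry}. This means that the injectivity radius is positive and that the curvature and each of its covariant derivatives are bounded. We put
$$L=\sqrt{-1}\Lambda\partial\db=\tfrac12\Delta,\qquad P_s=e^{sL},$$
and we write $p_s(x,y)$ for the kernel of $P_s$.

A Higgs bundle $(E,\theta)$ is a holomorphic vector bundle, here of rank $r\ge2$, with a holomorphic $\operatorname{End}E$-valued $1$-form $\theta$ such that $\theta\wedge\theta=0$. The operator $D''=\db+\theta$ acts on endomorphisms by $D''u=\db u+[\theta,u]$. The mean curvature of a Hermitian metric $h$ is
$$K_h=\sqrt{-1}\Lambda\big(F_h+[\theta,\theta^{*h}]\big),$$
and $K_h^\perp$ is its trace-free part. We call $h$ \emph{Hermitian--Einstein} (abbreviated H.E.) if $K_h^\perp=0$. The metric on $\det E$ will be kept fixed. If that metric is flat and $\dim_{\mathbb C}X=1$, the H.E.\ condition is Hitchin's equation.

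A \emph{bounded Higgs bundle} is a quadruple $\E=(X,E,\theta,h_0)$ in which $F_{h_0}$, $\theta$ and each of their covariant derivatives are bounded. We abbreviate $K_0=K_{h_0}^\perp$. Endomorphisms are measured in the Hilbert--Schmidt norm, taken with respect to $h_0$ unless another metric is indicated. A metric $h=h_0e^\sigma$ is \emph{admissible} if $\sigma$ is trace-free, self-adjoint, and bounded together with each covariant derivative. By Proposition~\ref{interior} below, an H.E.\ metric is admissible as soon as
\begin{equation}\label{qi}
\det h=\det h_0,\qquad C^{-1}h_0\le h\le Ch_0 .
\end{equation}
We say that $\E$ \emph{splits} if there is a bounded endomorphism $\pi\ne0,\Id$ with $\pi^2=\pi$ and $D''\pi=0$.

Let $\E_j$ be bounded Higgs bundles of the same rank and dimension, with bounds independent of $j$, and let $x_j\in X_j$. By Cheeger--Gromov compactness, a subsequence of $(\E_j,x_j)$ converges to a pointed bounded Higgs bundle $(\E',x')$. That is, the members of an exhaustion of $X'$ embed in $X_j$ with $x'\mapsto x_j$, the embeddings are covered by unitary bundle maps, and the pulled back metrics, complex structures, connections and Higgs fields converge in $C^\infty_\loc$. We use these maps without mention to transport objects to $X'$.

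When $\E_j=\E$ for all $j$, we call $\E'$ a \emph{limit of} $\E$. It is a \emph{limit at infinity} if $x_j$ leaves every compact set. Every other limit is $\E$ itself. A \emph{closed family} is a set of bounded Higgs bundles with common bounds that contains all pointed limits of sequences of its members. A diagonal argument shows that the limits of $\E$ form a closed family, and so do its limits at infinity.

A \emph{subobject} of $\E$ is a saturated coherent $\theta$-invariant subsheaf $S\subset E$ of rank $0<k<r$. A local generator of $\det S$ gives a holomorphic section $w$ of $\bigwedge^kE$ that vanishes only in codimension at least two. The \emph{degree density} of $S$ is the distribution
\begin{equation}\label{density}
\delta_S^h=-L\log|w|_h^2-\frac kr\tr K_h .
\end{equation}
It is a locally integrable function. If $\pi$ is the $h$-orthogonal projection onto $S$, then $\pi\in W^{1,2}_\loc$ and the Chern--Weil formula (see \cite{Si}) reads
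\begin{equation}\label{CW}
\delta_S^h=\tr(K_h^\perp\pi)-|D''\pi|_h^2 .
\end{equation}
So $\delta_S:=\delta_S^{h_0}$ is bounded above, and we may define, with values in $[-\infty,\infty)$,
\begin{equation}\label{deg}
\deg_t(S,x)=\int_1^tP_s\delta_S(x)\,ds,\qquad \mu(S,x)=\limsup_{t\to\infty}\frac{\deg_t(S,x)}t .
\end{equation}
We call $\E$ \emph{stable} if $\mu(S,x)<0$ for every subobject $S$ of every limit $\E'$ of $\E$ and every $x\in X'$. We call it \emph{semistable} if $\mu(S,x)\le0$ for all these $S$ and $x$.

On a compact manifold $\mu(S,x)$ is a positive multiple of the slope of $S$ minus the slope of $E$, and there are no other limits. There these definitions reduce to the usual ones.

\subsection{Background}

The model for this paper is the theorem of Narasimhan--Seshadri \cite{NS}, Donaldson \cite{Do1}, Uhlenbeck--Yau \cite{UY}, Hitchin \cite{Hi} and Simpson \cite{Si}.

\begin{proposition}\label{compact}
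A Higgs bundle over a compact K\"ahler manifold is stable if and only if it is indecomposable and has an H.E.\ metric.
\end{proposition}

The extension of this theorem to noncompact manifolds has been pursued since Simpson's paper, which treats a class of manifolds of finite volume. See \cite{ZZZ} for the Gauduchon case. Mochizuki \cite{Mo} allows infinite volume, provided the mean curvature of $h_0$ is dominated by a suitable integrable function. Bando \cite{Ba} and Ni--Ren \cite{NR} start from a metric that is nearly H.E.\ at infinity. S\'a Earp \cite{SE} and Jacob--Walpuski \cite{JW} treat cylindrical ends. In all these results the error $K_0$ is integrable or small at infinity.

If $K_0$ is merely bounded, the degree of a subsheaf is a divergent integral, and as far as we know no stability criterion has been found. This is the situation for Higgs bundles over the hyperbolic plane $\mathbb H^2$ or over a surface of infinite genus, and for instantons of bounded curvature and infinite energy on $\mathbb R^4$. Li and Mochizuki \cite{LM} construct harmonic metrics for the Hitchin section and related Higgs bundles on open hyperbolic surfaces, by comparison with a graded bundle. In their list of further questions they ask for a necessary and sufficient condition for holomorphic chains. They also ask whether the existence of a harmonic metric is preserved by $\theta\mapsto\tau\theta$, $\tau\in\mathbb C^*$.

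More is known on the side of flat bundles. Let $Y_r=\SL_r(\mathbb C)/\mathrm{SU}(r)$ be the space of Hermitian inner products of determinant one on $\mathbb C^r$. Let $d_y$ be the distance from $y\in Y_r$. Riestenberg and Smillie call a coarse Lipschitz map $f:\mathbb H^2\to Y_r$ \emph{stable} if, for some $t>0$,
\begin{equation}\label{RS}
P_t(d_y\circ f)(x)-d_y(f(x))\ge1\qquad(x\in\mathbb H^2,\ y\in Y_r).
\end{equation}
Iteration shows that this property is unaffected by rescaling the metric or by moving $f$ a bounded distance. The following is a special case of their existence and uniqueness theorems, which build on \cite{BH}.

\begin{proposition}\cite{RS}\label{flat}
Every stable map $\mathbb H^2\to Y_r$ is at bounded distance from a unique harmonic map.
\end{proposition}

This is the Donaldson--Corlette half of a non-abelian Hodge correspondence without a group action. We prove the other half, in every dimension.

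\subsection{Main results}

\begin{theorem}[The main theorem]\label{main}
For a bounded Higgs bundle $\E$ the following conditions are equivalent:

a) $\E$ is stable;

b) $\E$ has an H.E.\ metric satisfying \eqref{qi}, and no limit of $\E$ splits;

c) there are $C,c>0$ such that $\deg_t(S,x)\le C-ct$ for all $t\ge1$, all subobjects $S$ of all limits of $\E$, and all $x$.

The metric in b) is unique.
\end{theorem}

\begin{theorem}\label{semi}
A bounded Higgs bundle is semistable if and only if the infimum of $\sup_X|K_h^\perp|_h$ over all admissible metrics $h$ is zero.
\end{theorem}

\begin{theorem}\label{infinity}
A bounded Higgs bundle is stable if and only if all its limits at infinity are stable.
\end{theorem}

A bounded $\SL_r$-Higgs bundle is a bounded Higgs bundle with $\tr\theta=0$ and with a holomorphic trivialization of $\det E$ of length one. Isomorphisms are required to preserve $D''$ and the trivialization, and to be bounded with bounded inverse.

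\begin{theorem}\label{NAH}
Passing to the Higgs bundle of the harmonic representative gives a bijection between

(i) stable maps $\mathbb H^2\to Y_r$, up to bounded distance and the action of $\SL_r(\mathbb C)$, and

(ii) isomorphism classes of stable bounded $\SL_r$-Higgs bundles over $\mathbb H^2$.
\end{theorem}

\begin{remark}
For compact manifolds, Theorem~\ref{semi} is due to Jacob \cite{Ja} and Li--Zhang \cite{LZ}. Corollary~\ref{LMcor} answers the two questions of Li and Mochizuki for bounded Higgs bundles without split limits. It says nothing about unbounded ones. Riestenberg and Smillie raise the question of a Hodge correspondence for a special class of stable maps, those with positive boundary values. Theorem~\ref{NAH} covers all stable maps, but we do not identify that class on the Higgs side.
\end{remark}

Section~2 contains the proof of Theorem~\ref{main}, and Section~3 the proofs of the other three theorems.

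The method is suggested by Kalaj's proof \cite{Ka} that quasiconformal harmonic maps are co-Lipschitz. He supposes that the estimate fails along a sequence of points and recentres the map at these points. The limit solves the equation for a new metric, and a local structure theorem shows that it cannot exist. We recentre at the points where approximate solutions of the H.E.\ equation are farthest from $h_0$. Here too the limit lives on a new geometric object, and this is the reason why stability is tested on limits. The local structure theorem is now the regularity theorem of Uhlenbeck and Yau.

The construction of a destabilizing subsheaf from diverging metrics is due to Uhlenbeck--Yau and Simpson. Their argument integrates over $X$. We replace that integration by the heat flow, evaluated at an almost maximal point. Maximum point arguments of this kind were used for harmonic maps in \cite{BH,RS}. Averaged degrees also occur in Seip's densities \cite{Se} and in the theory of Lyapunov exponents \cite{DD}.

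The next example shows that it is not enough to test the subobjects of $\E$ itself.

\begin{example}
On the unit disk with the metric of curvature $-1$, let $\mathcal K$ be the canonical bundle. Let $E=\mathcal K^{1/2}\oplus\mathcal K^{-1/2}$ with the induced metric $h_0$. Let $\theta$ be $1-z$ times the identity map $\mathcal K^{1/2}\to\mathcal K^{-1/2}\otimes\mathcal K$. The only subobject is $\mathcal K^{-1/2}$, and its degree density is $-1/2$. However, the limit along $x_j\to1$ has zero Higgs field, and there $\mathcal K^{1/2}$ is a subobject with $\mu=1/2$. By Theorem~\ref{semi}, $\E$ has no admissible H.E.\ metric.
\end{example}

\section{The proof of the main theorem}

We need three known results. The first extends Donaldson's solution of the Dirichlet problem \cite{Do2}.

\begin{proposition}\cite[Section 5]{ZZZ}\label{dirichlet}
Let $(E,\theta)$ be a Higgs bundle with a metric $h_0$ over a compact connected K\"ahler manifold with nonempty smooth boundary, and let $\varepsilon>0$. Then there is a smooth metric $h=h_0e^\sigma$ such that $K_h+\varepsilon\sigma=0$, and $\sigma=0$ on the boundary.
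\end{proposition}

\begin{proposition}[{\cite{BS}, \cite[Theorem C.1]{JW}}]\label{interior}
Let $\E$ be bounded and let $h=h_0e^\sigma$ be smooth on a unit ball. Suppose that $|\sigma|\le A$ and $|\Lambda F_h|\le A$ there. Then the $C^{1,1/2}$ norm of $\sigma$ on the concentric ball of radius $1/2$ is bounded in terms of $A$ and the bounds of $\E$.
\end{proposition}

Suppose in particular that $\tr\sigma=0$, $|\sigma|\le A$ and $K_h^\perp+\varepsilon\sigma=0$ with $0\le\varepsilon\le1$. Then Proposition~\ref{interior} and Schauder theory give interior bounds for all derivatives of $\sigma$, independent of $\varepsilon$.

The third result is of local nature.

\begin{proposition}[Uhlenbeck--Yau \cite{UY}, see also \cite{Po}]\label{UYreg}
Let $\pi\in W^{1,2}_\loc$ be an orthogonal projection with $(\Id-\pi)\db\pi=0$. Then $\pi$ is almost everywhere the projection onto a saturated coherent subsheaf.
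\end{proposition}

If moreover $(\Id-\pi)[\theta,\pi]=0$, this subsheaf is $\theta$-invariant.

We also use standard properties of the heat kernel in bounded geometry (see for instance \cite{CLY}). We have $P_s1=1$. The kernel and its derivatives obey Gaussian upper bounds, and
\begin{equation}\label{lower}
p_s(x,y)\ge c(R)>0\qquad(1\le s\le2,\ d(x,y)\le R).
\end{equation}
The constants are uniform in a closed family. If $(\E_j,x_j)\to(\E',x')$, then $p_s(x_j,y)\to p_s(x',y)$ locally uniformly in $s>0$ and $y$.

These facts give a semicontinuity property. Let $g_j$ on $X_j$ and $g$ on $X'$ be functions with a common lower bound $-C$. Suppose that $\int\chi g\le\liminf\int\chi g_j$ for all continuous $\chi\ge0$ of compact support. Then
\begin{equation}\label{lsc}
\int_1^tP_sg(x')\,ds\le\liminf_{j\to\infty}\int_1^tP_sg_j(x_j)\,ds .
\end{equation}
Indeed, since $P_s1=1$ we may add $C$ to all the functions. We may then discard the complement of a large compact set on the right.

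The proof of Theorem~\ref{main} is divided into four lemmas.

\begin{lemma}\label{change}
a) Let $h=h_0e^\sigma$ be admissible, and define $\deg^h_t$ as in \eqref{deg} using $\delta_S^h$. Then $\deg_t^h(S,x)$ and $\deg_t(S,x)$ are both $-\infty$, or they differ by at most $2\sqrt r\sup|\sigma|$.

b) If $\E$ splits, then for every $x$ it has a subobject with $\mu(S,x)\ge0$.
\end{lemma}

\begin{proof}
Let $\delta,\tilde\delta$ be locally integrable and bounded above. Suppose that $\tilde\delta=\delta-L\varphi$ as distributions, with $\varphi$ bounded. We claim that
\begin{equation}\label{cobound}
\int_1^tP_s\tilde\delta\,ds=\int_1^tP_s\delta\,ds-P_t\varphi+P_1\varphi .
\end{equation}
Put $G=\int_1^tp_s(x,\cdot)\,ds$, so that $LG=p_t(x,\cdot)-p_1(x,\cdot)$. Take cutoff functions $0\le\chi_R\le1$, equal to $1$ on $B(x,R)$, with uniformly bounded first and second derivatives. Then
$$\int\chi_RG\,\tilde\delta=\int\chi_RG\,\delta-\int\varphi\,L(\chi_RG).$$
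By the Gaussian bounds, the last integral tends to $\int\varphi\,LG$. The other two converge in $[-\infty,\infty)$ to the integrals without cutoff, by Fatou's lemma. This proves \eqref{cobound}.

For a), note that $\tr K_h=\tr K_{h_0}$. By \eqref{density}, $\delta_S^h=\delta_S-L\varphi$ with $\varphi=\log(|w|_h^2/|w|^2_{h_0})$, and $|\varphi|\le\sqrt r\,|\sigma|$.

For b), let $S_1,S_2$ be the image and the kernel of a bounded idempotent $\pi$ with $D''\pi=0$. Let $w_1,w_2$ be local generators of their determinants. The function
$$\varphi=\log\frac{|w_1\wedge w_2|^2}{|w_1|^2|w_2|^2}$$
is globally defined, and it is bounded because $\pi$ is bounded. By \eqref{density}, $\delta_{S_1}+\delta_{S_2}=L\varphi$. So \eqref{cobound} gives $\mu(S_1,x)+\mu(S_2,x)\ge0$.
\end{proof}

For a self-adjoint endomorphism $u$ and $A>0$ put
\begin{equation}\label{Q}
Q_A(u)=\int_0^A\big|e^{\tau u/2}(D''u)e^{-\tau u/2}\big|^2\,d\tau .
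\end{equation}

\begin{lemma}\label{perturbed}
For every $0<\varepsilon\le1$ there is an admissible metric $h=h_0e^\sigma$ such that $K_h^\perp+\varepsilon\sigma=0$. It satisfies $\varepsilon|\sigma|\le\sup|K_0|$ and
\begin{equation}\label{identity}
\tfrac12L|\sigma|^2=\tr(K_0\sigma)+\varepsilon|\sigma|^2+Q_1(\sigma).
\end{equation}
\end{lemma}

\begin{proof}
We first check that \eqref{identity}, a pointwise form of an identity of Simpson \cite{Si}, holds for every local solution with $\tr\sigma=0$. Put $h_\tau=h_0e^{\tau\sigma}$ and $D'_\tau=\partial_{h_\tau}+\theta^{*h_\tau}$. Then $\frac d{d\tau}K_{h_\tau}=\sqrt{-1}\Lambda D''D'_\tau\sigma$. Since $\sigma$ is self-adjoint for $h_\tau$, the Leibniz rule gives
$$\frac d{d\tau}\tr(K_{h_\tau}\sigma)=-\tfrac12L|\sigma|^2+|D''\sigma|^2_{h_\tau}.$$
The last term is the integrand of $Q_1(\sigma)$. Integrating over $0\le\tau\le1$ and using the equation, we get \eqref{identity}.

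Let $\Omega\Subset X$ be a smooth domain. Solve a Poisson equation to find $v$ with $\tr K_{e^vh_0}=0$ on $\Omega$, and apply Proposition~\ref{dirichlet} to $e^vh_0$. The trace of the equation is $L\tr\sigma=\varepsilon\tr\sigma$, so $\tr\sigma=0$. A scalar factor does not change $K^\perp$. Hence $h=h_0e^\sigma$ solves $K_h^\perp+\varepsilon\sigma=0$ on $\Omega$.

At an interior maximum of $|\sigma|$, \eqref{identity} gives $\varepsilon|\sigma|\le\sup|K_0|$. Now let $\Omega$ exhaust $X$ and use the interior estimates.
\end{proof}

The next lemma is the central step.

\begin{lemma}\label{blowup}
Let $\F$ be a closed family. Let $\E_j\in\F$ and $0<\varepsilon_j\le1$, and let $\sigma_j$ be given by Lemma~\ref{perturbed}. Suppose that
$$M_j:=\sup|\sigma_j|\to\infty,\qquad\varepsilon_jM_j\to\eta\ge0 .$$
Then some $\E'\in\F$ has a subobject $S$ and a point $x'$ with $\mu(S,x')\ge\eta/2$.
\end{lemma}

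\begin{proof}
Let $B$ be a common bound for $|K_0|$ on $\F$. Put
$$u_j=\frac{\sigma_j}{M_j},\qquad\psi_j=\frac{M_j}2\big(1-|u_j|^2\big)\ge0 ,$$
and choose $x_j$ with $\psi_j(x_j)\le1$. A change of variable in \eqref{Q} gives $Q_1(\sigma_j)=M_jQ_{M_j}(u_j)$. So \eqref{identity} becomes
$$-L\psi_j=g_j:=\tr(K_0u_j)+\varepsilon_jM_j|u_j|^2+Q_{M_j}(u_j),$$
and $g_j\ge-B$. For fixed $j$, the function $\psi_j$ and its derivatives are bounded. Therefore
$$P_t\psi_j(x_j)+\int_0^tP_sg_j(x_j)\,ds=\psi_j(x_j)\le1 .$$
It follows that
\begin{equation}\label{key}
P_1\psi_j(x_j)\le1+B,\qquad\int_1^tP_sg_j(x_j)\,ds\le1+B\quad(t\ge1).
\end{equation}
These bounds depend neither on $j$ nor on $t$.

Pass to a subsequence such that $(\E_j,x_j)\to(\E',x')$. Then $\E'\in\F$. By \eqref{lower} and the first bound in \eqref{key},
$$\int_{B(x_j,R)}\big(1-|u_j|^2\big)\le\frac{C(R)}{M_j}\to0 .$$
For $M_j\ge1$ we have $Q_{M_j}(u_j)\ge Q_1(u_j)\ge e^{-2}|D''u_j|^2$. Also $|\nabla u_j|^2=2|\db u_j|^2$, since $u_j$ is self-adjoint. So the second bound in \eqref{key}, with $t=2$, shows that $u_j$ is bounded in $W^{1,2}_\loc$. A further subsequence converges to a self-adjoint endomorphism $u$ of $E'$, weakly in $W^{1,2}_\loc$ and almost everywhere. We have
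\begin{equation}\label{norm}
\tr u=0,\qquad|u|=1\quad\text{a.e.}
\end{equation}

Fix $A>0$. The endomorphisms $e^{\pm\tau u_j/2}$ converge boundedly almost everywhere. Hence $e^{\tau u_j/2}(D''u_j)e^{-\tau u_j/2}$ converges weakly in $L^2_\loc(X'\times[0,A])$ to the same expression in $u$. As $Q_{M_j}\ge Q_A$ for large $j$, we can apply \eqref{lsc} with $g=\tr(K_0u)+\eta+Q_A(u)$. Letting $A\to\infty$ by monotone convergence, we obtain
\begin{equation}\label{limit}
\int_1^tP_s\big(\tr(K_0u)+\eta+Q_\infty(u)\big)(x')\,ds\le1+B\qquad(t\ge1).
\end{equation}
In particular $Q_\infty(u)<\infty$ almost everywhere.

For eigenvalues $a,b$ of $u$ at a point, let $\beta_{ab}$ be the block of $D''u$ that maps the $a$-eigenspace to the $b$-eigenspace. Then
$$Q_\infty(u)=\sum_{a,b}|\beta_{ab}|^2\int_0^\infty e^{\tau(b-a)}\,d\tau .$$
Consequently, almost everywhere,
\begin{equation}\label{blocks}
\beta_{ab}=0\ \text{ for }a\le b,\qquad Q_\infty(u)=\sum_{a>b}\frac{|\beta_{ab}|^2}{a-b}.
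\end{equation}
The diagonal blocks vanish, so $\db\tr u^m=m\tr(u^{m-1}\db u)=0$ for every $m$. The functions $\tr u^m$ are real, hence constant. Thus $u$ has constant eigenvalues $\nu_1<\dots<\nu_l$, with constant multiplicities. By \eqref{norm}, $l\ge2$ and $\nu_l-\nu_1\le2$.

For $1\le i<l$ let $\pi_i$ be the spectral projection onto the eigenvalues $\le\nu_i$, and put $c_i=\nu_{i+1}-\nu_i$. Each $\pi_i$ is a polynomial in $u$ with constant coefficients, so it lies in $W^{1,2}_\loc$. By the chain rule and \eqref{blocks}, the blocks of $D''\pi_i$ are
$$-\frac{\beta_{ab}}{a-b}\quad\text{for }a>\nu_i\ge b,$$
and all its other blocks vanish. Hence $(\Id-\pi_i)D''\pi_i=0$. By Proposition~\ref{UYreg}, $\pi_i$ is the projection onto a subobject $S_i$.

Since the sum of those $c_i$ for which $a>\nu_i\ge b$ equals $a-b$, we have
$$\sum_ic_i|D''\pi_i|^2=Q_\infty(u).$$
Moreover $u=\nu_l\Id-\sum c_i\pi_i$ and $\tr K_0=0$. So \eqref{CW} gives
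$$\tr(K_0u)+Q_\infty(u)=-\sum_ic_i\delta_{S_i}.$$
Now \eqref{limit} says that
$$\sum_ic_i\deg_t(S_i,x')\ge\eta(t-1)-1-B\qquad(t\ge1).$$
Dividing by $t$, we get $\sum c_i\mu(S_i,x')\ge\eta$. As $c_i>0$ and $\sum c_i\le2$, one of the $S_i$ has the required property.
\end{proof}

\begin{lemma}\label{gap}
Let $\F$ be a closed family in which no member has an $h_0$-orthogonal projection $\pi\ne0,\Id$ with $D''\pi=0$. Then there is $c>0$ such that
\begin{equation}\label{gapeq}
P_s\big(|D''\pi|^2\big)\ge c\qquad(s\ge1)
\end{equation}
for every member and every orthogonal projection $\pi\in W^{1,2}_\loc$ of constant rank $0<k<r$. If in addition $h_0$ is H.E.\ for every member, then $\deg_t(S,x)\le-c(t-1)$ for all subobjects.
\end{lemma}

\begin{proof}
By the semigroup property it suffices to treat $s=1$. Suppose that $P_1(|D''\pi_j|^2)(x_j)\to0$ for projections $\pi_j$ on members $\E_j$. We may assume that they have the same rank and that $(\E_j,x_j)\to(\E',x')$. By \eqref{lower}, $D''\pi_j\to0$ in $L^2_\loc$. So a subsequence of $\pi_j$ converges, weakly in $W^{1,2}_\loc$ and almost everywhere, to an orthogonal projection $\pi$ of the same rank with $D''\pi=0$. This contradicts the hypothesis. The last assertion follows from \eqref{CW}.
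\end{proof}

It is convenient to prove the equivalences for a whole family at once.

\begin{proposition}\label{family}
For a closed family $\F$ the following are equivalent:

a) $\mu(S,x)<0$ for all subobjects of all members and all $x$;

b) no member splits, and there is $A$ such that every member has an admissible H.E.\ metric $h_0e^\sigma$ with $|\sigma|\le A$;

c) there are $C,c>0$ such that $\deg_t(S,x)\le C-ct$ for all $t\ge1$, all subobjects of all members and all $x$.
\end{proposition}

\begin{proof}
Assume a). No member splits, by Lemma~\ref{change}~b). By Lemma~\ref{blowup}, the solutions from Lemma~\ref{perturbed} satisfy $|\sigma|\le A$, with $A$ independent of the member and of $\varepsilon$. (The numbers $\varepsilon_jM_j$ are bounded, so they converge along a subsequence.) By the interior estimates, on each member these solutions subconverge as $\varepsilon\to0$ to an H.E.\ metric with $|\sigma|\le A$. This gives b).

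Assume b). Consider all $(X,E,\theta,h)$ such that $(X,E,\theta,h_0)\in\F$ and $h=h_0e^\sigma$ is an admissible H.E.\ metric with $|\sigma|\le A$. By the interior estimates they form a closed family. An $h$-orthogonal projection is bounded with respect to $h_0$, so this family satisfies the hypotheses of Lemma~\ref{gap}. Thus $\deg^h_t\le-c(t-1)$, and Lemma~\ref{change}~a) gives c).

Finally, c) clearly implies a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\F$ be the family of all limits of $\E$. By the interior estimates, an H.E.\ metric on $\E$ with $|\sigma|\le A$ induces one on every limit, with the same $A$. So the equivalence of a), b) and c) is Proposition~\ref{family}.

Let $h_1,h_2$ be two H.E.\ metrics satisfying \eqref{qi}, and write $h_2=h_1s$. Then $\det s=1$, so $\tr s\ge r$, with equality only where $s=\Id$. Since $K_{h_1}=K_{h_2}$, we have \cite[Lemma 3.1]{Si}
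$$L\tr s=\big|(D''s)s^{-1/2}\big|_{h_1}^2 .$$
Suppose that $\sup\tr s>r$, and recentre at points where $\tr s$ tends to its supremum. On a limit we obtain $h_1'$ and $s'$ satisfying the same identity, and $\tr s'$ attains its maximum. So $\tr s'$ is a constant greater than $r$, and $D''s'=0$. Being holomorphic and self-adjoint, $s'$ is parallel for $h_1'$. It is not scalar, because $\det s'=1$. A spectral projection of $s'$ then splits the limit, contrary to b). Hence $h_1=h_2$.
\end{proof}

\section{Applications}

\begin{proof}[Proof of Theorem~\ref{semi}]
Let $h$ be admissible with $|K_h^\perp|_h\le\tau$. It induces such a metric on every limit. By \eqref{CW}, the degree densities for this metric are at most $\sqrt r\,\tau$. So $\mu(S,x)\le\sqrt r\,\tau$ by Lemma~\ref{change}~a). If $\tau$ can be taken arbitrarily small, then $\E$ is semistable.

Conversely, let $\E$ be semistable. The metrics of Lemma~\ref{perturbed} satisfy $|K_h^\perp|_h=\varepsilon|\sigma|$. Suppose that $\varepsilon_j\sup|\sigma_j|\to\eta>0$ along a sequence $\varepsilon_j\to0$. Then $\sup|\sigma_j|\to\infty$, and Lemma~\ref{blowup} gives a subobject of a limit with $\mu>0$. This is impossible, so $\varepsilon\sup|\sigma|\to0$.
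\end{proof}

We shall use the following observation twice. Since $\delta_S$ is bounded above, Tonelli's theorem gives
$$P_\tau\big(\deg_T(S,\cdot)\big)(x)=\int_{\tau+1}^{\tau+T}P_s\delta_S(x)\,ds .$$
Adding over consecutive intervals of length $T-1$, we see that for $T>1$
\begin{equation}\label{iterate}
\limsup_{\tau\to\infty}P_\tau\big(\deg_T(S,\cdot)\big)(x)<0\quad\Longrightarrow\quad\mu(S,x)<0 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{infinity}]
Limits of a stable bundle are stable by definition. For the converse, assume that the limits at infinity are stable. We only have to test the subobjects of $\E$ itself. Apply Proposition~\ref{family} to the family of limits at infinity. It gives $T>2$ such that $\deg_T\le-2$ for all their subobjects.

We claim that there is a compact set $Z\subset X$ such that $\deg_T(S,x)\le-1$ for all subobjects $S$ of $\E$ and all $x\notin Z$. Otherwise there are $x_j\to\infty$ and subobjects $S_j$ of one rank with $\deg_T(S_j,x_j)>-1$. We may assume that $(\E,x_j)\to(\E',x')$. By \eqref{CW} and \eqref{lower}, the projections $\pi_j$ onto $S_j$ are bounded in $W^{1,2}_\loc$. A subsequence converges weakly and almost everywhere to a projection $\pi$ of the same rank with $(\Id-\pi)D''\pi=0$. By Proposition~\ref{UYreg}, it defines a subobject $S'$ of $\E'$. Now \eqref{lsc}, applied to $g_j=-\delta_{S_j}$, gives $\deg_T(S',x')\ge-1$. This contradiction proves the claim.

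Hence $\deg_T(S,\cdot)\le-1+C\mathbf 1_Z$. The manifold $X$ is complete and has infinite volume, so it carries no nonzero harmonic function in $L^2$. By the spectral theorem $P_\tau\mathbf 1_Z\to0$ in $L^2$, and therefore
$$P_{\tau+1}\mathbf 1_Z(x)=\langle p_1(x,\cdot),P_\tau\mathbf 1_Z\rangle\to0 .$$
By \eqref{iterate}, $\mu(S,x)<0$.
\end{proof}

\begin{remark}
Thus a modification of a stable bundle over a compact set is again stable. As another example, let $X$ be asymptotic to $\mathbb R\times S^1\times D$ with $D$ compact K\"ahler. Let $\E$ be asymptotic to the pull-back of a stable bundle on $D$. By Proposition~\ref{compact} this pull-back satisfies condition b) of Theorem~\ref{main}. So $\E$ has an admissible H.E.\ metric. This is the existence statement of \cite{SE,JW} for vector bundles. We need no rate of convergence at infinity, and we do not obtain their decay estimates.
\end{remark}

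\begin{proof}[Proof of Theorem~\ref{NAH}]
We recall the usual dictionary. A map $f:\mathbb H^2\to Y_r$ is a metric $h$ on the trivial bundle. Write the trivial connection as $\nabla+\Phi$, with $\nabla$ unitary and $\Phi$ self-adjoint. Then $f$ is harmonic if and only if $\nabla^*\Phi=0$. In that case $\nabla^{0,1}$ and $\theta=\Phi^{1,0}$ define an $\SL_r$-Higgs bundle $\E_f$, whose reference metric $h$ is H.E. Every $\SL_r$-Higgs bundle with an H.E.\ metric arises in this way, from a map that is unique up to $\SL_r(\mathbb C)$.

By elliptic regularity, $\E_f$ is bounded if and only if $f$ is Lipschitz. Its limits are then the bundles $\E_{f'}$, where $f'$ is a limit of maps $g_j\circ f\circ\gamma_j$ with $g_j\in\SL_r(\mathbb C)$ and $\gamma_j\in\mathrm{PSL}_2(\mathbb R)$.

Let $W\subset\mathbb C^r$ be a fixed subspace, let $w$ generate $\det W$, and let $\pi$ be the $h$-orthogonal projection onto $W$. As $W$ is constant,
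$$(\Id-\pi)(\nabla\pi)\pi=-(\Id-\pi)\Phi\pi,\qquad d\log|w|_h^2=-2\tr(\pi\Phi).$$
The first relation gives $|\nabla\pi|^2=|[\Phi,\pi]|^2=|D''\pi|^2$. Taking the divergence of the second, we get
\begin{equation}\label{flatCW}
L\log|w|^2_h=|D''\pi|^2 .
\end{equation}

We claim that a Lipschitz harmonic map $f$ is stable if and only if $\E_f$ is stable. Normalize the distance in $Y_r$ to be the Euclidean norm of the vector of logarithms of singular values.

Suppose first that $\E_f$ is stable. No limit splits, so \eqref{gapeq} holds. Fix $x\in\mathbb H^2$ and $y\in Y_r$. Choose a $y$-orthonormal basis $b_1,\dots,b_r$ that is orthogonal for $f(x)$, with
$$|b_i|_{f(x)}=e^{\rho\lambda_i},\qquad\rho=d_y(f(x)),\qquad\lambda_1\ge\dots\ge\lambda_r,$$
where $\lambda$ is a unit vector with $\sum\lambda_i=0$. Put $w_k=b_1\wedge\dots\wedge b_k$ and $c_k=\lambda_k-\lambda_{k+1}$. Then $c_k\ge0$ and $\sum c_k\ge r^{-1/2}$. For $q\in Y_r$, the number $\log|w_k|_q$ is at most the sum of the $k$ largest logarithmic singular values of $q$ relative to $y$. Summation by parts and the Cauchy--Schwarz inequality give
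$$\sum_kc_k\log|w_k|_q\le d_y(q),$$
with equality at $q=f(x)$. By \eqref{flatCW} and \eqref{gapeq},
$$P_t(d_y\circ f)(x)-d_y(f(x))\ge\frac12\sum_kc_k\int_0^tP_s\big(|D''\pi_k|^2\big)(x)\,ds\ge\frac{c(t-1)}{2\sqrt r}.$$
So $f$ is stable.

Suppose next that $f$ is stable. By dominated convergence, \eqref{RS} holds with the same $t$ for every limit $f'$. It also holds for $f'$ with any Busemann function in place of $d_y$. Assume that $\E_{f'}$ has an orthogonal projection $\pi\ne0,\Id$ with $D''\pi=0$. Then $\nabla\pi=0$ and $[\Phi,\pi]=0$, so the image of $\pi$ is a fixed subspace $W$. By \eqref{flatCW}, $\log|w|_{f'}$ is harmonic. It is also Lipschitz, hence invariant under $P_t$. But up to a positive factor and an additive constant, $q\mapsto\log|w|_q$ is the Busemann function of a ray that contracts $W$ and dilates its orthogonal complement. This contradicts \eqref{RS}. So Lemma~\ref{gap} applies to the limits of $\E_f$, and $\E_f$ is stable. The claim is proved.

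Now let a stable map be given. By Proposition~\ref{flat} it has a unique harmonic representative $f$. This map is stable, and it is Lipschitz by Cheng's gradient estimate (see \cite{RS}). So $\E_f$ is stable, and the map from (i) to (ii) is well defined.

If $\E_{f_1}$ and $\E_{f_2}$ are isomorphic, the uniqueness in Theorem~\ref{main} shows that the isomorphism is unitary. Then $f_2=gf_1$ for some $g\in\SL_r(\mathbb C)$, so the map is injective.

Finally, let $\E$ be stable. By Theorem~\ref{main} it is isomorphic to $\E_f$ for a Lipschitz harmonic map $f$. The limits of $\E_f$ are those of $\E$ with quasi-isometric metrics, so they do not split. Hence $\E_f$ is stable by Theorem~\ref{main}, and $f$ is stable by the claim. So the map is surjective.
\end{proof}

We turn to the questions of \cite{LM}. A \emph{chain} over a Riemann surface is an orthogonal direct sum $E=L_1\oplus\dots\oplus L_r$ of holomorphic line bundles, with $\theta=\sum\theta_j$ and $\theta_j:L_j\to L_{j+1}\otimes\mathcal K$. Put $S_k=L_{k+1}\oplus\dots\oplus L_r$.

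\begin{corollary}\label{LMcor}
a) Suppose that $\E=(X,E,\theta,h_0)$ has an admissible H.E.\ metric and that no limit of $\E$ splits. Then $(X,E,\tau\theta,h_0)$ has a unique admissible H.E.\ metric for every $\tau\in\mathbb C^*$.

b) Let $\E$ be a bounded chain such that $\inf_x\sup_{B(x,1)}|\theta_j|>0$ for $1\le j<r$. Then $\E$ has an admissible H.E.\ metric if and only if for each $1\le k<r$ there is $T>1$ with
\begin{equation}\label{chain}
\sup_{x\in X}\deg_T(S_k,x)<0 .
\end{equation}
The metric is then unique and diagonal.
\end{corollary}

\begin{proof}
Scaling $\theta$ changes neither the subobjects of the limits nor the densities \eqref{density}. So it preserves stability, and a) follows from Theorem~\ref{main}.

In b), every limit is a chain in which no $\theta_j$ vanishes identically. Its Higgs field is generically a regular nilpotent endomorphism, so its only subobjects are the $S_k$. These are nested, so no limit splits. If an admissible H.E.\ metric exists, then Theorem~\ref{main}~c) gives \eqref{chain}. Conversely, the functions $\delta_{S_k}$ are smooth with bounded derivatives, so \eqref{chain} passes to all limits. By \eqref{iterate}, $\E$ is stable, and Theorem~\ref{main} gives existence and uniqueness.

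For $|\zeta|=1$, the automorphism $\operatorname{diag}(\zeta,\zeta^2,\dots,\zeta^r)$ conjugates $\theta$ to $\zeta\theta$, and the H.E.\ equations of these two fields coincide. By uniqueness the metric is invariant under these automorphisms. Hence it is diagonal.
\end{proof}

\subsection{Open problems}

a) Our results do not decide whether an admissible H.E.\ metric exists when $\E$ is semistable and some limit splits. The trivial bundle and the bundles considered in \cite{Ba} are of this kind. What is the right notion of polystability?

b) Is there a version of Theorem~\ref{main} that allows the injectivity radius to tend to zero? It should include Simpson's theorem for manifolds with cusps.

c) In complex dimension at least two, which condition on the Chern forms forces the connection $\nabla_h+\theta+\theta^{*h}$ of the H.E.\ metric to be flat? An answer would be the first step in extending Theorem~\ref{NAH} to the complex ball.

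\end{document}
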